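\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\dett{{\det}_2}

\title{Trajectories of Lorentz process with inverse power law forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lorentz process, long range forces, Boltzmann--Grad limit, linear Boltzmann equation without cut-off}

\begin{document}

\begin{abstract}
A particle moves in $\RR^d$, $d\ge3$, among Poisson distributed centres, each of which repels it with the untruncated potential $(\eps/r)^s$. We prove that, in the Boltzmann--Grad limit, its trajectory converges in distribution to the process of the linear Boltzmann equation without angular cut-off. The result holds for every $s>(d-1)/2$, which is the whole range where the collision operator exists. In dimension three it covers all the inverse power laws that decay faster than the Coulomb potential.
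\end{abstract}
\maketitle

\section*{Introduction}
In the {\bf Lorentz process with long range forces}, a point particle obeys Newton's law in the field of infinitely many fixed random centres. We work in $\RR^d$ with $d\ge3$. The centres form a Poisson process $\omega$ of intensity $\mu:=\eps^{1-d}$ (the {\bf Boltzmann--Grad scaling}). A centre $c$ creates the potential $(\eps/|x-c|)^s$, with $s>(d-1)/2$, and {\bf this potential is not truncated}. The force is
$$F(x):=\lim_{r\to\infty}\sum_{c\in\omega,\ |x-c|\le r}\frac{s\,\eps^s(x-c)}{|x-c|^{s+2}}.$$
The series converges absolutely if $s>d-1$. In general the limit exists in probability and has a version which is smooth outside $\omega$. Given $v_0\ne0$, the Lorentz process $(x^\eps_t,v^\eps_t)$ is the solution of $\dot x=v$, $\dot v=F(x)$ starting from $(0,v_0)$.

Let $\vartheta(b)$ be the deflection caused by the potential $r^{-s}$ at unit speed and impact parameter $b$. For $b\in v^\perp$, set $v':=\cos\vartheta(|b|)\,v+\sin\vartheta(|b|)\,|v|\,b/|b|$. The {\bf Boltzmann process} $(\mathsf x_t,\mathsf v_t)$ is the Markov process starting from $(0,v_0)$ with generator $v\cdot\nabla_x+\mathcal L$, where
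$$\mathcal Lg(v):=|v|^{1-\frac{2(d-1)}s}\lim_{n\to\infty}\int_{b\in v^\perp,\ |b|\le n}\big(g(v')-g(v)\big)\,db .$$
Its velocity jumps infinitely often in every time interval. As $\vartheta(b)$ is of order $b^{-s}$ for large $b$, the operator $\mathcal L$ exists precisely when $s>(d-1)/2$.

For obstacles of finite range, the kinetic limit is due to Gallavotti \cite{Gal} and Spohn \cite{Spo}; see also \cite{BBS,LT}. Desvillettes and Pulvirenti \cite{DP} obtained the equation without cut-off, in the plane, from power laws truncated at a distance $\eps^a$ with $a<1$ close to $1$. Potentials of infinite range were treated by Ayi \cite{Ayi} for a tagged particle in an interacting gas, and by Egginton and Theil \cite{ET} in an ideal gas. Both works need a faster than exponential decay. Nota, Simonella and Vel\'azquez \cite{NSV} constructed the force fields of true power laws and predicted, in dimension three, a Boltzmann limit for $s>1$. The derivation for long range interactions is listed as open in \cite[Section 2.1]{BGSR}; see also \cite{Fou}. The recent long time derivations of the nonlinear equation \cite{DHM,DJW,OAI} concern hard spheres or short range potentials. To our knowledge, the limit had not been proved for any untruncated power law.

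\begin{thm}\label{thm1}
Let $d\ge3$, $s>(d-1)/2$, $v_0\ne0$ and $t_*>0$. As $\eps\to0$, the Lorentz process is defined on $[0,t_*]$ with probability tending to $1$. For all $t_1,\dots,t_n\in[0,t_*]$,
$$\big(x^\eps,v^\eps_{t_1},\dots,v^\eps_{t_n}\big)\longrightarrow\big(\mathsf x,\mathsf v_{t_1},\dots,\mathsf v_{t_n}\big)$$
in distribution in $C([0,t_*],\RR^d)\times\RR^{dn}$.
\end{thm}

\begin{coro}\label{coro}
Let the initial position and velocity be independent of $\omega$, with density $f_0$. Then their law at time $t$ converges weakly to the law $f_t$ of the Boltzmann process started from $f_0$, which is a weak solution of
$$\partial_tf+v\cdot\nabla_xf=\mathcal Lf.$$
\end{coro}

One of our lemmas follows the way P\`ene \cite{Pene} counts the self-intersections of the periodic Lorentz process. She turns a piece of trajectory into a {\bf virtual obstacle}. The invariance of the measure then gives the mass of everything that meets this piece, whatever its exact position. We use this idea to show that the limit trajectory has no self-intersection, so that disjoint virtual walls can be laid across it. We then slide the centres along these walls so that they follow the trajectory, and the invariance of the volume shows that they still form a Poisson process.

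The tails of the potential make this change of variables depend on the future, and most of the work is to show that it remains almost measure preserving. Its finite range prototype is the change of variables of \cite{Gal}. Moving the points of a Poisson process is an idea of Bismut \cite{Bis}, and regularized determinants were used for anticipating transformations by Ramer \cite{Ram}. Our proof does not cover the plane, where the limit trajectory does intersect itself, nor the Coulomb potential, for which a Landau equation is expected.

Section \ref{prelim} contains the notation and the facts on truncated potentials. In Section \ref{main} we reduce Theorem \ref{thm1} to a comparison between the true and the truncated dynamics. The change of variables is introduced in Section \ref{change} and inverted in Section \ref{stab}. Its Jacobian is estimated in Section \ref{jac}, and the comparison follows in Section \ref{end}.

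\section{Lorentz process and Boltzmann process}\label{prelim}
By homogeneity, a rescaling of time, space and $\eps$ reduces the problem to $|v_0|=1$. Note that $s>1$.

\subsection{The force}
Let $\phi$ be smooth and nonincreasing on $[0,\infty)$, constant near $0$ and equal to $r^{-s}$ for $r\ge1$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $R\ge2$ a power of $2$, we set $\phi_R(r):=\phi(r)\chi(r/R)$ and
$$k^0:=-\nabla\big[\phi_R(|\cdot|/\eps)\big],\qquad k^1:=-\nabla\big[(\phi-\phi_R)(|\cdot|/\eps)\big].$$
These kernels are odd, and they are square integrable with all their derivatives. Hence their sums over centred balls converge in $L^2(\PP)$ to the compensated integrals
$$F^j(x):=\int k^j(x-c)\,\big(\omega(dc)-\mu\,dc\big),$$
which have smooth versions by the Sobolev embedding. We call $F^0$ the {\bf near force} and $F^1$ the {\bf tail}. At distance larger than $\eps$ from $\omega$ we have $F=F^0+F^1$. The {\bf truncated process} is the motion in the field $F^0$.

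\subsection{The truncated process}
We recall some classical facts on repulsive scattering. The function $\vartheta$ is a decreasing diffeomorphism from $(0,\infty)$ onto $(0,\pi)$. Along an orbit of $\phi_R$ with impact parameter $b$, the total variation of the velocity is $O((1+b)^{-s})$, uniformly in $R$. For bounded $b$, the velocities along these orbits converge uniformly to those for $\phi$ as $R\to\infty$.

Let $\vartheta_R$ be the deflection for $\phi_R$, and $\mathsf v^R$ the corresponding jump process on the sphere. The spherical harmonics of degree $j$ are eigenfunctions of its generator. The eigenvalue is $\int(c_j(\cos\vartheta_R(|b|))-1)\,db$, for a polynomial $c_j$ with $c_j(1)=1$, and it converges by dominated convergence. Thus $\mathcal L$ generates a Feller semigroup, and $\mathsf v^R$ converges in distribution to $\mathsf v$ in the Skorokhod space \cite[Theorem 19.25]{Kal}.

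For unit vectors $u,u'$, let $\mathcal H(u,u')$ be the closure of the set of velocities on the orbit of $\phi$ that comes in with velocity $u$ and leaves with velocity $u'$. We put $\mathcal H(u,u):=\{u\}$. This set depends continuously on $(u,u')$. If $u'\ne-u$, it consists of nonzero combinations of $u$ and $u'$ with nonnegative coefficients. We define the closed set
$$\mathcal H:=\{(t,\mathsf x_t,u)\ :\ t\ge0,\ u\in\mathcal H(\mathsf v_{t-},\mathsf v_t)\}.$$
The following is a form of the theorem of \cite{Gal,Spo}. Here and below, ``$R$ large and $\eps$ small'' allows the bound on $\eps$ to depend on $R$.

\begin{prop}\label{trunc}
Let $\eta>0$. For $R$ large and $\eps$ small, the truncated process $(x_t,v_t)$ can be coupled with the Boltzmann process so that, with probability at least $1-\eta$, the point $(t,x_t,v_t)$ is within $\eta$ of $\mathcal H$ for all $t\le t_*+1$.
\end{prop}
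\begin{proof}
Fix $R$ and surround each centre by a sphere of radius $R\eps$. On unexplored ground, the times and rescaled impact parameters at which these spheres are met are Poisson with intensity $dt\,db$. The polygonal line with velocity $\mathsf v^R$ has almost surely no reversal and no self-intersection. So overlaps and returns to explored ground have a vanishing probability as $\eps\to0$. Outside these events, the truncated process is a succession of isolated scatterings, of duration $O(\eps)$, with the flight times and impact parameters of $\mathsf v^R$.

Now couple $\mathsf v^R$ and $\mathsf v$ so that they are close in the Skorokhod space. In a scattering with large impact parameter the velocity hardly changes. In the other ones it stays close to $\mathcal H(\mathsf v^R_{t-},\mathsf v^R_t)$, and we use the continuity of $\mathcal H(\cdot,\cdot)$.
\end{proof}

\subsection{Tubes}
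A {\bf tube} consists of positive numbers $\tau_*,\rho,c_*$ and of a smooth embedding $X$, with Jacobian $1$, of a neighbourhood of
$$\mathcal B:=[-\rho,\tau_*+\rho]\times\{b\in\RR^{d-1}:|b|\le9\rho\}$$
into $\RR^d$, such that $X(0,y_0)=0$ for some $|y_0|<\rho$. The first coordinate $T$ of $X^{-1}$ is called the {\bf level}. Its level sets are our virtual walls. We set $J:=[0,\tau_*]$ and
$$\mathcal D:=\{(X(\tau,y),v)\ :\ -\rho/2<\tau<\tau_*,\ |y|<\rho,\ |v|<5/4,\ v\cdot\nabla T>c_*\}.$$
The tube {\bf carries} the Boltzmann process if $(x,u)\in\mathcal D$ for every $(t,x,u)\in\mathcal H$ with $t\le t_*$.

In $\mathcal D$ we take the level $\tau$ as time and $z=(y,v)$ as unknown. Then $dt/d\tau=m(\tau,z):=(v\cdot\nabla T)^{-1}$, and $y'=P(\tau,z)$ for a smooth function $P$. We extend $m$ and $P$ to smooth functions with compact support in $\{-\rho<\tau<\tau_*+\rho,\ |y|<2\rho\}$, and we consider on $\RR$ the system
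\begin{equation}\label{full}
y'=P(\tau,z),\qquad v'=\mathbf 1_J(\tau)\,m(\tau,z)\,(F^0+F^1)(X(\tau,y)),\qquad z(0)=(y_0,v_0).
\end{equation}
Let $z$ be its solution, and $z^0$ the solution obtained when $F^1$ is omitted. Until it leaves $\mathcal D$, $z^0$ describes the truncated process. Likewise $z$ describes the Lorentz process until it leaves $\mathcal D$ or comes within $\eps$ of a centre.

\section{Proof of Theorem \ref{thm1}}\label{main}
\begin{prop}\label{tubes}
There is a countable family of tubes such that, almost surely, one of them carries the Boltzmann process.
\end{prop}
\begin{prop}\label{compar}
Fix a tube and $\eta>0$. For $R$ large and $\eps$ small, the Prokhorov distance between the laws of $z$ and $z^0$ in $C(J)$ is at most $\eta$. Moreover, with probability at least $1-\eta$, $z$ does not come within $\eps$ of a centre before it leaves $\mathcal D$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1} and of Corollary \ref{coro}]
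Write $\mathbf w^\eps$ and $\mathbf w$ for the two random variables of the theorem. Fix a tube and let $\mathcal E$ be the event that it carries the Boltzmann process. By Strassen's theorem, Proposition \ref{compar} provides a coupling of $z$ and $z^0$. We glue it to the coupling of Proposition \ref{trunc}, and we let $R\to\infty$ so slowly that all the errors tend to $0$ in probability as $\eps\to0$.

On $\mathcal E$ there is $\delta>0$ such that the part $t\le t_*+2\delta$ of $\mathcal H$ projects onto a compact subset of $\mathcal D$. So, up to an event of vanishing probability, the truncated process stays away from $\partial\mathcal D$ until time $t_*+\delta$. Then $z$ stays in $\mathcal D$ over the same levels and describes the Lorentz process, and the two clocks $\int m\,d\tau$ are uniformly close. As $\mathsf v$ is almost surely continuous at each $t_j$, the distance between $\mathbf w^\eps$ and $\mathbf w$ tends to $0$ in probability on $\mathcal E$.

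Let $\mathcal O$ be open and $\eta>0$. The events $\mathcal E$ are determined by $\mathbf w$. By Proposition \ref{tubes} and inner regularity, there are finitely many disjoint compact sets $\mathcal C_j\subset\mathcal O$, each served by a single tube, such that $\sum_j\PP(\mathbf w\in\mathcal C_j)\ge\PP(\mathbf w\in\mathcal O)-\eta$. Applying the above to disjoint neighbourhoods of the $\mathcal C_j$ in $\mathcal O$, we get
$$\liminf_{\eps\to0}\PP(\mathbf w^\eps\mbox{ is defined and belongs to }\mathcal O)\ge\PP(\mathbf w\in\mathcal O)-\eta .$$
This proves the theorem. The corollary follows by translation invariance and dominated convergence.
\end{proof}

Let us explain why Proposition \ref{compar} compares laws and not trajectories. A collision multiplies an error by about $1/\eps$. Hence the tail, although small, changes the centres that the particle meets, and $z$ is not close to $z^0$ in the same configuration. Moreover, the particle feels every centre from the start, so no part of $\omega$ is independent of its past. We will instead move the centres so that the particle keeps the same collisions. This needs a tube, and the next lemma provides one.

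\begin{lem}\label{simple}
Almost surely, $t\mapsto\mathsf x_t$ is injective.
\end{lem}
\begin{proof}
Fix $t$ and condition on the past up to $t$. As in \cite{Pene}, we regard the curve $\mathsf x([0,t])$ as a virtual obstacle. It is covered by $O(1/\delta)$ balls of radius $\delta$. The measure $dx\,dv$ on $\RR^d\times S^{d-1}$ is invariant for the Boltzmann process, and its flux into each ball is $O(\delta^{d-1})$. So the paths that meet the obstacle within a given time have mass $O(\delta^{d-2})$. Letting $\delta\to0$, we see that a process started from almost any state avoids the obstacle almost surely.

Let $\sigma_1<\sigma_2<\sigma_3$ be the first three jump times after $t$ with deflection at least $1/n$. After such a jump the velocity has a conditional density. So the law of the path up to $\sigma_3$ is absolutely continuous with respect to the one in which the velocity is redrawn uniformly at each $\sigma_j$. For the latter law, the displacements over $[\sigma_1,\sigma_2]$ and $[\sigma_2,\sigma_3]$ and the velocity $\mathsf v_{\sigma_3}$ are isotropic, independent, and independent of $\mathsf x_{\sigma_1}$. The convolution of the uniform measures on two spheres has a density. Hence $(\mathsf x_{\sigma_3},\mathsf v_{\sigma_3})$ has a density on the event that both displacements are nonzero, and on this event the obstacle is avoided after $\sigma_3$.

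As $n\to\infty$ we have $\sigma_3\to t$, and the displacements are eventually nonzero by right continuity of $\mathsf v$. It remains to let $t$ range over the rationals.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tubes}]
Being carried by a given tube is an open condition in the Skorokhod space over $[0,t_*]$, which is separable. So it is enough to construct a tube for one injective path whose velocity is never reversed.

We extend the path linearly to $[-a,t_*+a]$, with $a$ so small that it remains injective. The vector $\mathsf v_{t-}+\mathsf v_t$ has a positive scalar product with the velocities at times near $t$. A partition of unity then gives a smooth unit field $n(t)$ and $c>0$ such that $n(t)\cdot u\ge2c$ for $u\in\mathcal H(\mathsf v_{t-},\mathsf v_t)$. Let $E(t):\RR^{d-1}\to n(t)^\perp$ be a smooth, positively oriented family of isometries. Let $\mathsf x^\delta$ be a mollification of $\mathsf x$ at scale $\delta$, and set
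$$X_0(\tau,b):=\mathsf x^\delta_\tau+E(\tau)b,\qquad|b|\le r.$$
For $r$ small and $\delta\le r$, its Jacobian $j=n\cdot(\dot{\mathsf x}^\delta+E'b)$ lies in $[c,2]$. If $|x-\mathsf x^\delta_\tau|\le2r$, the derivative of $\sigma\mapsto n(\sigma)\cdot(x-\mathsf x^\delta_\sigma)$ is at most $-c$ on a neighbourhood of $\tau$ of fixed size. As $\mathsf x$ is injective, it follows that $X_0$ is injective for some $r$ independent of $\delta$. It also follows that $\mathsf x_t=X_0(t+O(\delta),O(\delta))$. The gradient of the level is $n/j$.

Replacing the coordinate $b_1$ by $\int_0^{b_1}j\,db_1$ makes the Jacobian equal to $1$. We take $\tau_*=t_*+a/2$, $c_*=c/2$, then $\rho$ small and $\delta$ much smaller. Finally we shift $\tau$ so that the origin has level $0$.
\end{proof}

\section{A change of variables}\label{change}
From now on the tube is fixed. Since $s>1$ and $2s>d-1$, we can choose $p$ and $\gamma$ with
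$$\max\big(1,(d-1)/s\big)<p<2,\qquad\max(1,d-1-s)<\gamma<s .$$
We write $[\zeta]_{p,I}$ for the $p$-variation of $\zeta$ on $I$, and $\|\zeta\|_{p,I}:=\sup_I|\zeta|+[\zeta]_{p,I}$. We omit $I$ when $I=\RR$. Primitives of functions on $J$ vanish at $0$ and are extended by constants. The constants $C$ never depend on $R$, on $\eps$, or on the parameter $\kappa$ introduced below.

\subsection{Sliding the centres}
Let $\psi$ be smooth, supported in $\{|b|<9\rho\}$ and equal to $1$ on $\{|b|\le7\rho\}$. For $a\in\RR^{d-1}$, the vector field with components
$$\frac1{d-2}\sum_j\partial_j\big(\psi(b)(a_ib_j-a_jb_i)\big)$$
is divergence free, and it equals $a$ on $\{|b|<7\rho\}$. Its time one map $\Theta_a$ preserves the volume, is smooth in $(a,b)$, and satisfies
\begin{equation}\label{transl}
\Theta_ab=b+a\quad\mbox{if }|a|\le3\rho\mbox{ and }\min(|\Theta_ab|,|b+a|)\le3\rho .
\end{equation}
Set $L:=C_0R\eps$, where $C_0$ is such that two points of the tube at distance at most $R\eps$ have levels differing by at most $L/2$. For a function $y$, we define
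$$\hat y(\tau):=2y(\tau-L)-y(\tau-2L),\qquad S_y(\tau,b):=X\big(\tau,\Theta_{\hat y(\tau)}b\big).$$
Thus $\hat y$ is a prediction of $y$, exact when $y$ is affine. The map $S_y$ acts wall by wall, so it is a volume preserving bijection from $\mathcal B$ onto $X(\mathcal B)$. The centres outside $X(\mathcal B)$ are never moved.

Let $G$ be a continuous function on $J$ with $G(0)=0$. We replace the tail by the forcing $dG$:
\begin{equation}\label{forced}
y'=P(\tau,z),\qquad v(\tau)=v_0+G(\tau)+\int_0^\tau\mathbf 1_J\,m(\sigma,z)\sum_{j=1}^Nk^0\big(X(\sigma,y)-c_j\big)\,d\sigma .
\end{equation}
This system can be read in two ways. We can prescribe the centres $c_j\in X(\mathcal B)$. We can also prescribe a configuration $\tilde\omega=\{\tilde c_j\}$ in $\mathcal B$ and put $c_j=S_y\tilde c_j$. Then the centres acting at level $\sigma$ depend only on $y$ before $\sigma-L/2$. So \eqref{forced} is a delay equation. It has a unique solution $z=\mathcal S(G)$, which depends smoothly on $G$.

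\begin{lem}\label{poisson}
For fixed $G$ and $N$, the map $\Gamma_G:(c_j)_j\mapsto(S_y^{-1}c_j)_j$, where $y$ solves \eqref{forced}, is a $C^1$ bijection from $X(\mathcal B)^N$ onto $\mathcal B^N$ with Jacobian $1$. In particular, if $\tilde\omega$ is Poisson with intensity $\mu$, then $\mathcal S(0)$ has the law of $z^0$.
\end{lem}
\begin{proof}
The delay equation gives the inverse map. Order the centres by level. The image of $c_j$ depends only on $c_j$ and on centres of lower level. So the derivative is block triangular, and its diagonal blocks are derivatives of $S_y^{-1}$.
\end{proof}

\subsection{The forces in the new variables}
Let $\tilde\omega$ be Poisson in $\mathcal B$ with intensity $\mu$, independent of the outer centres. Let $\mathfrak n:=\tilde\omega-\mu\,d\tau\,db$ be its compensated measure.

Fix a small $\ell_*<1$, depending on the tube. Let $\Lambda$ consist of $1$ and of the numbers $2^j\eps$ in $(R\eps,\ell_*]$. A dyadic partition of the potential gives
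$$k^0=\sum_{\ell=\eps,2\eps,\dots,R\eps}k_\ell,\qquad k^1=\sum_{\ell\in\Lambda}k_\ell,\qquad|D^jk_\ell(x)|\le C_j\eps^s(\ell+|x|)^{-s-1-j}.$$
Here $k_\ell$ is odd, and it is supported in $\{|x|\le\ell\}$ if $\ell<1$. At scale $\ell$, the size of a deflection and the collision rate are of order
$$\theta_\ell:=(\eps/\ell)^s\quad\mbox{and}\quad\lambda_\ell:=(\ell/\eps)^{d-1}.$$
For $\tau\in J$ and $(\tau+h,b)\in\mathcal B$, set
\begin{align*}
\mathcal K_\ell(\tau,z,q;h,b)&:=m(\tau,z)\,k_\ell\big(X(\tau,y)-X(\tau+h,\Theta_{y+hP(\tau,z)+\ell q}\,b)\big),\\
q_\ell[y](\tau,h)&:=\ell^{-1}\big(\hat y(\tau+h)-y(\tau)-hy'(\tau)\big).
\end{align*}
The point $(\tau+h,b)$ of $\tilde\omega$ contributes $\mathcal K_\ell$, taken at $q=q_\ell[y](\tau,h)$, to $v'(\tau)$.

Choose $C_1$ so that $\mathcal K_\ell=0$ for $|h|\ge C_1\ell$, and so that $2L\le C_1\ell$ for $\ell\in\Lambda$. Put $U_\ell(\tau):=[\tau-2C_1\ell,\tau+2C_1\ell]$. For functions on $[-C_1\ell,C_1\ell]$ we use the norm $|q|_\ell:=\sup|q|+\ell\,\mathrm{Lip}(q)$. Since $q_\ell$ vanishes on affine functions,
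\begin{equation}\label{qosc}
|q_\ell[y](\tau,\cdot)|_\ell\le C\osc_{U_\ell(\tau)}y'\qquad(\ell\in\Lambda).
\end{equation}
As $P$ is bounded, we may restrict $q$ to a fixed ball. Then, for $\ell\le\ell_*$, formula \eqref{transl} applies on the support of $\mathcal K_\ell$. There $|b|\le C\ell$, and the derivatives in $(z,q)$ of the argument of $k_\ell$ are $O(\ell)$. Hence, at every scale and for every $j$,
\begin{equation}\label{Kbound}
|D^j_{z,q}\mathcal K_\ell|\le C_j\,\theta_\ell\,\ell^{-1}\,\mathbf 1_{\{|h|+|b|\le C\ell\}}.
\end{equation}

For a Lipschitz function $q$, let
$$\mathcal N_\ell(\tau,z,q):=\int\mathcal K_\ell(\tau,z,q(h);h,b)\,d\mathfrak n .$$
Let $\mathcal M_\ell(\tau,H)$ be the integral of $\mathcal K_\ell$ against $\mathfrak n$ over $\{h\le H\}$, seen as a function of $z$ and of a constant $q$. For $\ell=1$, we add to both quantities $m$ times the compensated force of the outer centres. We set
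$$\Xi_\ell(\tau):=\sup_H\|\mathcal M_\ell(\tau,H)\|_{C^3}.$$
An integration by parts gives
$$\mathcal N_\ell(\tau,z,q)=\mathcal M_\ell(\tau,C_1\ell)\big(z,q(C_1\ell)\big)-\int_{-C_1\ell}^{C_1\ell}\partial_q\mathcal M_\ell(\tau,h)\big(z,q(h)\big)\,q'(h)\,dh .$$
Therefore, for bounded $|q|_\ell$, the derivatives in $(z,q)$ satisfy
\begin{equation}\label{Nbound}
|D^j\mathcal N_\ell(\tau,z,q)|\le C\,\Xi_\ell(\tau),\qquad j=0,1,2.
\end{equation}
This bound holds for all $q$ at once, so it applies to functions that depend on $\tilde\omega$.

Since $S_y$ preserves the volume, the term $mF^1$ along $z$, in the configuration $S_y\tilde\omega$, is
\begin{equation}\label{tail}
\mathcal T[z](\tau):=\sum_{\ell\in\Lambda}\mathcal N_\ell\big(\tau,z(\tau),q_\ell[y](\tau,\cdot)\big).
\end{equation}
We also need the forces along straight lines, and a third field which will appear in the Jacobian:
$$\mathcal F^0(\tau,z):=\sum_{\ell\le R\eps}\mathcal N_\ell(\tau,z,0),\qquad\mathcal F^1(\tau,z):=\sum_{\ell\in\Lambda}\mathcal N_\ell(\tau,z,0),$$
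$$\mathcal F^2(\tau,z):=\sum_{\ell\in\Lambda}\int\frac{2(h-L)_+-(h-2L)_+}{\ell}\,\tr\big(\partial_q\mathcal K_\ell(\tau,z,0;h,b)\,\partial_vP(\tau,z)\big)\,d\mathfrak n .$$
Let $\mathcal W^j$ be the primitive of $\mathcal F^j$ in $\tau$, seen as a path in the space of $C^2$ functions of $z$.

\subsection{Good configurations}
Only the points $(\tau_i,\eps b_i)$ of $\tilde\omega$ with $\tau_i$ within $L$ of $J$ and $|b_i|\le CR$ can contribute to \eqref{forced} or to $\mathcal F^0$. We call them the {\bf near points}, and we set
$$I_i:=[\tau_i-2L,\tau_i+L],\qquad\beta_i:=1+|b_i|,\qquad w_i:=R\beta_i^{-s-1}.$$
The compensator in $\mathcal F^0$ vanishes, because $\int k^0=0$. So $\mathcal F^0$ is a finite sum over the near points.

\begin{prop}\label{good}
For every $\eta>0$ there is $A$ with the following property. For every $\kappa>0$, for $R$ large and $\eps$ small, with probability at least $1-\eta$, the intervals $I_i$ are disjoint and contained in $J$, and
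\begin{gather}
[\mathcal W^0]_p+\sum_i\beta_i^{-2s}\le A,\qquad\sum_iw_i\le R^\gamma,\label{G1}\\
[\mathcal W^1]_p+[\mathcal W^2]_p+\sum_{\ell\in\Lambda}\sqrt\ell\,\|\Xi_\ell\|_{L^2(J)}\le\kappa,\label{G2}\\
\max_i\sum_{\ell\in\Lambda}\int_{J\cap\{|\tau-\tau_i|\le4C_1\ell\}}\Xi_\ell(\tau)\,d\tau\le\kappa R^{-\gamma}.\label{G3}
\end{gather}
\end{prop}
\begin{proof}
The pairs $(\tau_i,b_i)$ are Poisson with intensity $1$ in a bounded set. This gives the claim on the $I_i$, since $L\to0$ for fixed $R$. It also gives
$$\EE\sum_i\beta_i^{-2s}\le C,\qquad\EE\sum_iw_i\le C(R+R^{d-1-s})\log R=o(R^\gamma).$$

Let $\|\cdot\|$ be a Hilbert Sobolev norm in $(z,q)$ that dominates the $C^3$ norm. The process $H\mapsto\mathcal M_\ell(\tau,H)$ is a martingale. Doob's inequality and \eqref{Kbound} give
\begin{equation}\label{Xi}
\EE\,\Xi_\ell(\tau)^2\le C\mu\,\ell^d\,\theta_\ell^2\,\ell^{-2}=C\theta_\ell^2\lambda_\ell/\ell .
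\end{equation}
The outer term satisfies this bound too, because $2s+2>d$. So the last sum in \eqref{G2} has expectation $O(R^{(d-1)/2-s})$. The scale $\ell=1$ contributes at most $C\int\Xi_1$ to $[\mathcal W^1]_p+[\mathcal W^2]_p$.

Let $W$ be the contribution of a scale $\ell<1$ to one of the $\mathcal W^j$. By \eqref{Kbound}, one point changes $W$ by at most $C\theta_\ell$. The variance formula for Poisson integrals then gives, for every interval $I$,
$$\EE\Big\|\int_IW'\Big\|^2\le C\theta_\ell^2\lambda_\ell|I|,\qquad\EE\Big(\int_I\|W'\|\Big)^2\le C\theta_\ell^2\big(\lambda_\ell|I|+\lambda_\ell^2|I|^2\big).$$
Let $\mathcal P_j$ be the partition of $J$ into $2^j$ equal intervals. A path $\zeta$ that vanishes at their endpoints satisfies $[\zeta]_p^p\le C\sum_{I\in\mathcal P_j}[\zeta]_{p,I}^p$. Telescoping the linear interpolations of $W$, we obtain
$$[W]_p\le C\sum_{j=0}^n\Big(\sum_{I\in\mathcal P_j}\Big\|\int_IW'\Big\|^p\Big)^{1/p}+C\Big(\sum_{I\in\mathcal P_n}\Big(\int_I\|W'\|\Big)^p\Big)^{1/p}.$$
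Take $2^n=\lambda_\ell$. As $p<2$,
$$\EE[W]_p\le C\sum_{j\le n}2^{j/p}\,\theta_\ell\,(\lambda_\ell2^{-j})^{1/2}\le C\theta_\ell\lambda_\ell^{1/p}=C(\ell/\eps)^{\frac{d-1}p-s}.$$
The exponent is negative. Summing over the scales and using Markov's inequality, we get \eqref{G1} and \eqref{G2}.

For \eqref{G3} we use the Mecke formula. The mean number of near points is bounded for fixed $R$. So it suffices to add one deterministic near point to $\tilde\omega$, and to show that the bound fails at this point with vanishing probability as $\eps\to0$. The added point changes the sum by at most $C\sum_{\Lambda}\theta_\ell\le CR^{-s}$, which is less than $\kappa R^{-\gamma}/2$ for $R$ large. Without it, \eqref{Xi} bounds the expectation of the sum by $C\sum_\Lambda\sqrt\ell\,(\eps/\ell)^{s-(d-1)/2}$, which tends to $0$ with $\eps$.
\end{proof}

We call such a configuration {\bf good}. In the next two sections a good configuration is fixed. The constants may depend on $A$, the number $\kappa$ is small in terms of $A$, and $R^\gamma L\le1$. Sums over $\ell$ run over $\Lambda$.

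\section{A stability result}\label{stab}
We define
$$\|G\|_*:=[G]_p+\sum_iw_i\osc_{I_i}G.$$
Let $\mathcal G$ be the set of continuous $G$ with $G(0)=0$, $\|G\|_*\le1$ and $\max_i\osc_{I_i}G\le1/R$. It is convex and complete. For $G\in\mathcal G$ and $z=\mathcal S(G)$, we write $\delta z=D\mathcal S\,\delta G$ for the solution of the linearized equation, with $\tilde\omega$ fixed. The variation $\delta G$ is allowed to have a jump.

Let $f_i(\tau)$ be the contribution of the near point $i$ to the integrand of \eqref{forced}. Let $r_i(\tau)$ be the difference between $f_i(\tau)$ and the contribution of this point to $\mathcal F^0(\tau,z(\tau))$. Thus
\begin{equation}\label{veq}
v(\tau)=v_0+G(\tau)+\int_0^\tau\mathcal F^0(\sigma,z(\sigma))\,d\sigma+\sum_i\int_0^\tau r_i .
\end{equation}
We set $\sigma_i:=\tau_i-2L$ and $\nu_i:=\beta_i^{-2s}+w_i(\osc_{I_i}G+L)$. By \eqref{G1}, $\sum_i\nu_i\le A+2$.

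\begin{lem}\label{one}
With $Z:=|\delta z(\sigma_i)|$ and $O:=\osc_{I_i}\delta G$, we have
$$\int|r_i|\le C\nu_i,\qquad\int|\delta r_i|\le C(\nu_iZ+w_iO),\qquad\int|\delta f_i|\le Cw_i(Z+O).$$
\end{lem}
\begin{proof}
The functions $f_i$ and $r_i$ vanish unless $h:=\tau_i-\tau$ satisfies $|h|\le L$. Put $\varrho:=\beta_i+|h|/\eps$. Then $\varrho\le CR$, and $\eps^{-1}\int\varrho^{-a}d\tau\le C\beta_i^{1-a}$ for $a\ge s$. We have $f_i=\Phi(\tau,z,e)$ and $r_i=\Phi(\tau,z,e)-\Phi(\tau,z,0)$, where
$$e(\tau):=\hat y(\tau_i)-y(\tau)-hy'(\tau),\qquad\Phi(\tau,z,e):=m\,k^0\big(X(\tau,y)-X(\tau_i,y+hP+e+\eps b_i)\big).$$
If $|e|\le C\eps$, the argument $x$ of $k^0$ satisfies $\eps+|x|\ge\eps\varrho/C$, and its derivative in $z$ is $O(\eps\varrho)$. In this case
\begin{equation}\label{Phi}
|\partial_z^j\partial_e^l\Phi|\le C\eps^{-1}\varrho^{-s-1}(\eps\varrho)^{-l},\qquad j,l\in\{0,1\}.
\end{equation}

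The quantity $e$ is linear in $y'$ and vanishes when $y'$ is constant. Suppose that $y'=u_1+u_2$, with $u_1$ absolutely continuous and constant on $[\sigma_i,\tau_i-L]$. The contribution of $u_1$ to $e$ vanishes at $\tau_i-L$ and has derivative $-hu_1'$. Hence
\begin{equation}\label{e}
|e(\tau)|\le\int_{\sigma_i}^\tau|\tau_i-\sigma|\,|u_1'(\sigma)|\,d\sigma+CL\sup_{[\sigma_i,\tau]}|u_2| .
\end{equation}
We take $u_1(\tau):=P\big(\sigma_i,y(\sigma_i),v(\sigma_i)+\int_{\sigma_i}^\tau f_i\big)$. Then $|u_1'|\le C|f_i|$ and $|u_2|\le C(\osc_{I_i}G+L)$.

The distance to the centre is always at least $|h|/C$, so $|f_i|\le C\eps^{-1}(1+|h|/\eps)^{-s-1}$. As $s>1$, \eqref{e} gives $|e|\le C\eps$. Now \eqref{Phi} is available, and \eqref{e} improves to
$$|e|\le C\eps\zeta,\qquad\zeta:=\beta_i^{1-s}+R(\osc_{I_i}G+L)\le3 .$$
Thus $|r_i|\le C\eps^{-1}\varrho^{-s-2}\zeta$. Since $\beta_i^{-s-1}\zeta=\nu_i$, this proves the first bound.

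For the variations, put $Y(\tau):=\int_{\sigma_i}^\tau\varrho\,|\delta f_i|$. On $[\sigma_i,\tau]$ we have $|\delta z|\le CZ'$, with $Z':=Z+O+Y(\tau)$. Moreover
$$|\delta u_1'|\le C(|f_i|Z'+|\delta f_i|),\qquad|\delta u_2|\le C\big(O+(\osc_{I_i}G+L)Z'\big).$$
So \eqref{e}, applied to $\delta y'$, gives $|\delta e|\le C\eps(\zeta Z+RO+Y)$. By \eqref{Phi},
$$Y'\le C\eps^{-1}\big(\varrho^{-s}(Z+Y)+\varrho^{-s-1}RO\big).$$
Gronwall's lemma yields $Y\le C(\beta_i^{1-s}Z+\beta_i^{-s}RO)$. The third bound follows, because $\varrho\ge\beta_i$ and $\beta_i^{-s}\le Cw_i$. Finally, \eqref{Phi} gives
$$|\delta r_i|\le C\eps^{-2}\varrho^{-s-2}\big(|e|\,|\delta z|+|\delta e|\big)\le C\eps^{-1}\varrho^{-s-2}(\zeta Z+RO),$$
and the second bound follows by integration.
\end{proof}

We will use Young's inequality \cite{Young}. For $p<2$, a $C^1$ path $W$ and any bounded bilinear pairing, it states that
\begin{equation}\label{Y1}
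\Big[\int dW\,\zeta\Big]_{p,I}\le C\,[W]_{p,I}\,\|\zeta\|_{p,I}.
\end{equation}
Taking for $\zeta(\tau)$ the evaluation at $z(\tau)$, acting on $C^1$ functions, we get
\begin{equation}\label{Y2}
\Big[\int\partial_z^l\mathcal F^j(\tau,z(\tau))\,d\tau\Big]_{p,I}\le C\,[\mathcal W^j]_{p,I}\,(1+[z]_{p,I}),\qquad l=0,1.
\end{equation}

\begin{prop}\label{stable}
For every $G\in\mathcal G$, we have $[z]_p\le C$ and $\|\delta z\|_p\le C\|\delta G\|_*$.
\end{prop}
\begin{proof}
The function $I\mapsto[\mathcal W^0]_{p,I}^p$ is continuous and superadditive. So $J$ splits into a bounded number of intervals on which $C[\mathcal W^0]_{p,I}\le1/2$. On each of them, \eqref{veq}, \eqref{Y2} and Lemma \ref{one} give $[z]_{p,I}\le C+\frac12[z]_{p,I}$. This proves the first bound.

By \eqref{Y2}, the path $\mathcal A^0:=\int\partial_z\mathcal F^0(\tau,z)\,d\tau$ satisfies $[\mathcal A^0]_p\le C$. The linearized equations are
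$$\delta y'=\partial_zP\,\delta z,\qquad\delta v=\delta G+\int d\mathcal A^0\,\delta z+\sum_i\int\delta r_i .$$
Split $J$ into a bounded number of intervals $I=[a,a']$ on which $|I|+[\mathcal A^0]_{p,I}+\sum_{a<\sigma_i<a'}\nu_i$ is less than a small constant. By \eqref{Y1} and Lemma \ref{one},
$$\|\delta z\|_{p,I}\le\tfrac12\|\delta z\|_{p,I}+C\sup_{[0,a]}|\delta z|+C\|\delta G\|_* .$$
An induction on these intervals gives the second bound.
\end{proof}

We now choose $G$ so that the forcing is the true tail. Write $o_\ell(\zeta)(\tau):=[\zeta]_{p,U_\ell(\tau)}$. By superadditivity, and since $p<2$, we have $\int_Jo_\ell(\zeta)^2\le C\ell\,[\zeta]_p^2$. The Cauchy--Schwarz inequality and \eqref{G2} give
\begin{equation}\label{key}
\int_J\sum_\ell\Xi_\ell\,o_\ell(\zeta)\le C\kappa\,[\zeta]_p,\qquad\int_J\sum_\ell\ell\,\Xi_\ell\le C\kappa .
\end{equation}

\begin{prop}\label{fixed}
There is $G\in\mathcal G$ such that $z=\mathcal S(G)$ satisfies $G'=\mathcal T[z]$. This function $z$ is the solution of \eqref{full} in the configuration $S_y\tilde\omega$. Moreover $\sup|z-\mathcal S(0)|\le C\kappa$ and $\max_i\int_{I_i}|G'|\le C\kappa$.
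\end{prop}
\begin{proof}
Let $\Psi(G)$ be the primitive of $\mathcal T[\mathcal S(G)]$. By \eqref{qosc} and \eqref{Nbound},
$$|\mathcal T[z]-\mathcal F^1(\tau,z)|\le C\sum_\ell\Xi_\ell\,(\ell+o_\ell(z)).$$
So \eqref{Y2}, \eqref{G2} and \eqref{key} give $[\Psi(G)]_p\le C\kappa$. By \eqref{Nbound} and \eqref{G3}, $\int_{I_i}|\mathcal T[z]|\le C\kappa R^{-\gamma}$. With \eqref{G1}, we get $\|\Psi(G)\|_*\le C\kappa$ and $\Psi(\mathcal G)\subset\mathcal G$.

The derivative of \eqref{tail} is $\mathsf a\,\delta z+H\delta z$, where
$$\mathsf a(\tau):=\sum_\ell\partial_z\mathcal N_\ell,\qquad(H\delta z)(\tau):=\sum_\ell\partial_q\mathcal N_\ell\cdot q_\ell[\delta y](\tau,\cdot).$$
Let $\mathcal A$ be the primitive of $\mathsf a$. The argument just given shows that $[\mathcal A]_p\le C\kappa$ and $\int_{I_i}|\mathsf a|\le C\kappa R^{-\gamma}$. Hence, by \eqref{Y1},
\begin{equation}\label{asmall}
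\Big\|\int\mathsf a\,\delta z\Big\|_*\le C\kappa\,\|\delta z\|_p .
\end{equation}
As $\delta y'=\partial_zP\,\delta z$, we also have
$$|H\delta z|\le C\sum_\ell\Xi_\ell\,\big(o_\ell(\delta z)+(\ell+o_\ell(z))\sup|\delta z|\big).$$
By \eqref{key} and \eqref{G3}, the primitive of $H\delta z$ satisfies the bound \eqref{asmall} as well. By Proposition \ref{stable}, $\Psi$ is therefore a contraction of $\mathcal G$. Its fixed point satisfies $\|G\|_*\le C\kappa$. Applying Proposition \ref{stable} along the segment from $0$ to $G$ completes the proof.
\end{proof}

\section{Estimate of the Jacobian}\label{jac}
Fix the outer centres and $N$. For $c\in X(\mathcal B)^N$, set $\Gamma(c):=(S_y^{-1}c_j)_j$, where $y$ now solves the full system \eqref{full}. This is a $C^1$ map. Proposition \ref{fixed} gives a preimage $c$ of every good configuration.

\begin{prop}\label{det}
At this preimage, $|\det D\Gamma(c)|\le e^{C\kappa}$.
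\end{prop}

We use the regularized determinant of Hilbert--Schmidt operators on $L^2(J,\RR^d)$, see \cite[Chapter 9]{Sim}. The function $\zeta\mapsto\dett(I-\zeta B)$ is entire, and near $0$ it equals $\exp(-\sum_{n\ge2}\zeta^n\tr B^n/n)$. If $B$ has finite rank, then $\dett(I-B)=\det(I-B)e^{\tr B}$. We call $V$ a Volterra operator if its kernel $V(\tau,\tau')$ is bounded and vanishes for $\tau'>\tau$. In this case $\dett(I-V)=1$, so that
\begin{equation}\label{prod}
\dett\big((I-B)(I-V)\big)=\dett(I-B)\,e^{-\tr BV}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{det}]
\
\begin{itemize}
\item\underline{A formula for the Jacobian}. For $g=G'$ continuous, let $\Upsilon(g,c)$ be the term $mF^1$ along the solution of \eqref{forced} with prescribed centres $c$. The full system is the equation $g=\Upsilon(g,c)$, and at its solution $\Gamma(c)=\Gamma_G(c)$. The operator $V_0:=\partial_g\Upsilon$ is Volterra, and
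$$D\Gamma=\partial_c\Gamma_G+\partial_g\Gamma_G\,(I-V_0)^{-1}\,\partial_c\Upsilon .$$
Let $\Pi:=-\partial_c\Upsilon\,(\partial_c\Gamma_G)^{-1}\,\partial_g\Gamma_G$. This operator has finite rank. Its kernel is continuous, because $\Gamma_G$ depends on $g$ only through values of the position $y$. By Lemma \ref{poisson}, Sylvester's identity and \eqref{prod},
$$\det D\Gamma=\det\big(I-\Pi(I-V_0)^{-1}\big)=\dett(I-V_0-\Pi)\,e^{-\tr\Pi}.$$
Now $V_0+\Pi$ is the derivative of $\Upsilon$ in $g$ when $\tilde\omega$ is kept fixed. So $V_0+\Pi=V+K$, where $V:=\mathsf a\,D\mathcal S$ is Volterra and $K:=H\,D\mathcal S$, both acting on $\delta g=\delta G'$. Set $B:=K(I-V)^{-1}$. Using \eqref{prod} again, we obtain
\begin{equation}\label{formula}
\det D\Gamma=\dett(I-B)\,\exp(-\tr BV-\tr\Pi).
\end{equation}

\item\underline{Control of the kernels}. Let $w:=1+\sum_iw_i\mathbf 1_{I_i}$. Take a unit vector $\xi$ and the step $\delta G_0:=\xi\mathbf 1_{(\tau',\infty)}$, so that $\|\delta G_0\|_*\le w(\tau')$. Then $B(\cdot,\tau')\xi=H\delta z$, where
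$$\delta z=D\mathcal S\,\delta G,\qquad\delta G=\delta G_0+\int\mathsf a\,\delta z .$$
The kernel of $K$ is obtained in the same way, with $\mathsf a$ replaced by $0$. By \eqref{asmall} and Proposition \ref{stable}, $\|\delta G\|_*+\|\delta z\|_p\le Cw(\tau')$ in both cases. Define
$$\Omega_\ell(\tau):=\min\Big(1,\ \ell+o_\ell(z)+o_\ell(\mathcal A)+\sum_{i\,:\,I_i\cap U_\ell(\tau)\ne\emptyset}w_i\Big),\qquad\alpha:=\sum_\ell\Xi_\ell\,\Omega_\ell .$$
We have $\delta v-\delta G_0=\int\mathsf a\,\delta z+\sum_i\int\delta f_i$. By \eqref{Y1} and the third bound of Lemma \ref{one}, the oscillation of this function on $U_\ell(\tau)$ is at most $Cw(\tau')\Omega_\ell(\tau)$. The same is then true of $\delta y'-\partial_vP(\tau,z(\tau))\,\delta G_0$. Also $|q_\ell[y](\tau,\cdot)|_\ell\le C\Omega_\ell(\tau)$. So \eqref{qosc} and \eqref{Nbound} give
\begin{equation}\label{ker}
|B(\tau,\tau')-B_0(\tau,\tau')|+|K(\tau,\tau')-B_0(\tau,\tau')|\le C\alpha(\tau)\,w(\tau'),
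\end{equation}
where
$$B_0(\tau,\tau')\xi:=\sum_\ell\partial_q\mathcal N_\ell(\tau,z(\tau),0)\cdot q_\ell\big[(\cdot-\tau')_+\,\partial_vP(\tau,z(\tau))\,\xi\big](\tau,\cdot).$$
The term of scale $\ell$ vanishes if $\tau'\notin U_\ell(\tau)$, since $(\cdot-\tau')_+$ is then affine on $U_\ell(\tau)$. Thus $|B_0|\le CQ$, with
$$Q(\tau,\tau'):=\sum_\ell\Xi_\ell(\tau)\,\mathbf 1_{\{\tau'\in U_\ell(\tau)\}}.$$
We claim that
\begin{equation}\label{three}
\|Q\|_{L^2(J^2)}+\sup_{\tau'}\int_Jw(\tau)\,Q(\tau,\tau')\,d\tau+\int_Jw\,\alpha\le C\kappa .
\end{equation}
By \eqref{G1} and \eqref{G3}, $\int(w-1)\sum_\ell\Xi_\ell\le\kappa$, so we may replace $w$ by $1$. The first two terms are then bounded by \eqref{G2} and the Cauchy--Schwarz inequality. For the third one we use \eqref{key}. The sum over $i$ in $\Omega_\ell$ contributes at most $\sum_iw_i\kappa R^{-\gamma}\le\kappa$, by \eqref{G3} again.

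\item\underline{Control of $\dett(I-B)$}. We have $|B(\tau,\tau')|\le C(Q(\tau,\tau')+\alpha(\tau)w(\tau'))$. For $n\ge2$, insert this bound in the integral defining $\tr B^n$ and expand. The term containing only $Q$ is at most $C^n\|Q\|_{L^2}^n$. Every other term is $C^n$ times a product of factors $\int w\,Q^j\alpha$. By \eqref{three}, the norm of $Q$ on $L^1(w\,d\tau)$ is at most $C\kappa$, so such a factor is at most $(C\kappa)^{j+1}$. Hence $|\tr B^n|\le(C\kappa)^n$, and $|\dett(I-B)|\le e^{C\kappa}$.

\item\underline{Control of the two traces}. The kernels satisfy $BV=B-K$ at every point. So \eqref{ker} and \eqref{three} give $|\tr BV|\le C\int\alpha w\le C\kappa$.

For $\tau'>\tau$ the Volterra kernels vanish, so $\Pi(\tau,\tau')=K(\tau,\tau')$. We let $\tau'\downarrow\tau$ and use the continuity of the kernel of $\Pi$. In this limit, $q_\ell[(\cdot-\tau')_+](\tau,h)$ tends uniformly to $\ell^{-1}(2(h-L)_+-(h-2L)_+)$. Hence $\tr B_0(\tau,\tau')$ tends to $\mathcal F^2(\tau,z(\tau))$. By \eqref{ker}, \eqref{Y2} and \eqref{G2},
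$$|\tr\Pi|\le\Big|\int_J\mathcal F^2(\tau,z(\tau))\,d\tau\Big|+C\int_J\alpha w\le C\kappa .$$
\end{itemize}
The proposition now follows from \eqref{formula}.
\end{proof}

\section{Proof of Proposition \ref{compar}}\label{end}
We first check that the solution given by Proposition \ref{fixed} stays at distance larger than $\eps$ from the centres until it leaves $\mathcal D$. Outside the intervals $I_i$ no centre is within $R\eps$, and on $I_i$ only the centre $c_i$ of the near point $i$ can be. In $\mathcal D$, the energy
$$\tfrac12|v|^2+\phi_R(|x-c_i|/\eps)$$
has derivative $v\cdot G'$ on $I_i$. It is less than $25/32$ at $\sigma_i$, so it remains below $25/32+C\kappa<1$. Since $\phi_R\ge1$ on $[0,1]$, the claim follows.

Apply Proposition \ref{good} with $\eta/2$, and take $\kappa$ small. Let $\mathcal C$ be a closed subset of $C(J)$. Let $\mathcal U$ be the set of configurations $\omega$ such that
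\begin{itemize}
\item $z$ is at distance less than $\eta$ from $\mathcal C$;
\item $z$ does not come within $\eps$ of a centre before it leaves $\mathcal D$;
\item $|\det D\Gamma|\le e^{C\kappa}$.
\end{itemize}
Condition on the outer centres and on the number $N$ of inner ones. Then $\omega$ is uniform in $X(\mathcal B)^N$ and $\tilde\omega$ is uniform in $\mathcal B^N$, and these two sets have the same volume. By Propositions \ref{fixed} and \ref{det}, every good $\tilde\omega$ with $\mathcal S(0)\in\mathcal C$ belongs to $\Gamma(\mathcal U)$. The area formula, which does not require $\Gamma$ to be injective, gives
$$\mathrm{Leb}(\Gamma(\mathcal U))\le\int_{\mathcal U}|\det D\Gamma|\le e^{C\kappa}\,\mathrm{Leb}(\mathcal U).$$
Averaging, and using Lemma \ref{poisson}, we obtain
$$\PP(z^0\in\mathcal C)-\frac\eta2\le\PP\big(\tilde\omega\mbox{ is good},\ \mathcal S(0)\in\mathcal C\big)\le e^{C\kappa}\,\PP(\mathcal U)\le\PP(\mathcal U)+\frac\eta2 .$$
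As $\mathcal C$ is arbitrary, the Prokhorov distance is at most $\eta$. The choice $\mathcal C=C(J)$ gives the second assertion.\qed

\end{document}
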